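\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathpazo}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\AC}{\mathsf{AC}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\E}{\operatorname*{\mathbb{E}}}
\newcommand{\DT}{\mathsf{DT}_{\mathrm{depth}}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\brho}{\boldsymbol{\rho}}
\newcommand{\btau}{\boldsymbol{\tau}}
\newcommand{\bW}{\boldsymbol{W}}
\newcommand{\mass}{\operatorname{mass}}
\newcommand{\disc}{\operatorname{disc}}
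\newcommand{\cl}{\operatorname{cl}}
\newcommand{\hastad}{H\aa stad}

\title{Depth Hierarchy for $\AC^0$-Formulae Beyond the Parity Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\hastad's depth hierarchy theorem shows that one extra layer can make an AND-OR circuit exponentially smaller. For $d\ge3$, the known separations of depth $d$ from depth $d+1$ stop near size $2^{n^{1/(d-1)}}$, the complexity of parity. We prove a hierarchy theorem past this point. For every fixed $d\ge3$ and every $k$ between $n^{1/(d-1)}$ and a constant fraction of $n^{1/(d-2)}$, there is a function on $n$ bits that has $\Pi_d$-formulae of size $2^{O(k)}$ and whose $\Sigma_d$-circuit complexity is
\[ 2^{\Theta\left((nk)^{1/(d-1)}\right)}. \]
The ratio between depth-$d$ and depth-$(d+1)$ complexity can therefore be $2^{\Omega(n^{1/(d-2)})}$.

At depth three the ratio is $2^{\Omega(n)}$, which is optimal up to the constant in the exponent, and depth four is superpolynomially stronger at every size $2^{n^\alpha}$ with $1/3\le\alpha<1$. The separating functions contain random tables. The proof combines the criticality of $\AC^0$-formulae with the recent CNF decompositions of OpenAI, Chukhin, and Li and Zhong.
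\end{abstract}

\section{Introduction}

How much can one additional layer of gates save? For AND-OR circuits, Sipser \cite{Sipser} showed that the saving can be superpolynomial. Yao \cite{Yao} and \hastad\ \cite{Hastad} showed that it can be exponential: some linear-size formula of depth $d+1$ requires size $2^{n^{\Omega(1/d)}}$ at depth $d$. \hastad, Rossman, Servedio and Tan \cite{HRST} extended this to the average case. Parity gives another separation, since its complexity is $2^{\Theta(n^{1/(d-1)})}$ at depth $d$ and $2^{O(n^{1/d})}$ at depth $d+1$.

For $d=2$, the gap given by parity is a factor of $2^{\Omega(n)}$, the largest one could hope for. For $d\ge3$, all these separations occur at size $2^{O(n^{1/(d-1)})}$, and they say nothing about larger circuits. They leave open, for instance, whether every depth-four formula of size $S=2^{n^{0.6}}$ has a depth-three circuit of size $S^{O(1)}$. Counting formulae does not answer this, because there are fewer of the former than of the latter. Ilango \cite{Ilango} reached the exponential range by a lifting argument and obtained a gap of $2^{\Omega_d(n)}$ between formulae of consecutive depths, but that gap is \emph{additive}.

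The threshold $2^{n^{1/(d-1)}}$ is best explained by Rossman's notion of \emph{criticality} \cite{Rossman}. A function has criticality at most $\lambda$ if, under a $p$-random restriction, its decision tree depth is at least $t$ with probability at most $(p\lambda)^t$. Harsha, Molli and Shankar \cite{HMS} proved that formulae of depth $d$ and size $S$ have criticality $O(\frac{\log S}{d}+1)^{d-1}$. Every function on $n$ bits has criticality at most $n$. So once $S$ exceeds $2^{O(dn^{1/(d-1)})}$, the criticality bound no longer distinguishes the formula from an arbitrary function.

This threshold was recently crossed for explicit functions. OpenAI \cite{OpenAI} proved a $2^{\omega(\sqrt n)}$ lower bound at depth three. Chukhin \cite{Chukhin} strengthened it and extended it to every fixed depth, and Li and Zhong \cite{LZ} reached $2^{\Omega((n\log n)^{1/(d-1)})}$. These results gain a logarithmic factor in the exponent. We show that their tools give a polynomial gain in the hierarchy problem, where the separating function need not be explicit.

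Write $L^\Sigma_d(f)$ and $L^\Pi_d(f)$ for the least size of a depth-$d$ formula for $f$ whose top gate is OR and AND respectively, and $L_d(f)$ for the smaller of the two. The corresponding measures for circuits are $C^\Sigma_d$, $C^\Pi_d$ and $C_d$. Our main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ for which the following holds. Let $d\ge3$, $n\ge4$ and $k$ be integers with $C\log\log n\le k\le n^{1/(d-2)}/C$, and put $B:=(nk)^{1/(d-1)}$. Then some function $f\colon\zo^n\to\zo$ satisfies
\[ L^\Sigma_d(f)=2^{\Theta(dB)}\qquad\text{and}\qquad L^\Pi_d(f)\le 2^{O\left(k+dB/k^{1/(d-2)}\right)}, \]
with absolute implied constants. For fixed $d$, it also satisfies $C^\Sigma_d(f)=2^{\Theta(B)}$.
\end{theorem}

At depth three, this says that for all $n^{1/3}\le k\le n/C$ some AND-OR-AND formula of size $2^{O(k)}$ requires OR-AND-OR circuits of size $2^{\Theta(\sqrt{nk})}$. Different choices of $k$ give the following hierarchy theorems.

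\begin{corollary}\label{cor:hierarchy}
Let $n$ be sufficiently large. In items 1, 2 and 4, the depth $d\ge3$ is fixed. Each function below has $\Theta(n)$ variables.
\begin{enumerate}
\item Gap between consecutive depths: for every constant $c\ge1$, some function $g$ satisfies
\[ C_d(g)\ge 2^{\Omega(n^{1/(d-2)})}\cdot L_{d+1}(g)^c. \]
In particular, depth-three circuits can be larger than depth-four formulae by a factor of $2^{\Omega(n)}$.
\item Separation at intermediate sizes: for every constant $\alpha$ with $\frac{d-2}{d^2-3d+3}\le\alpha<\frac1{d-2}$, some function $g$ satisfies
\[ L_{d+1}(g)\le2^{O(n^\alpha)}\qquad\text{and}\qquad C_d(g)\ge2^{\Omega(n^{(1+\alpha)/(d-1)})}. \]
Here $(1+\alpha)/(d-1)>\alpha$. For $d=3$ the range is $1/3\le\alpha<1$.
\item Growing depth: there is an absolute constant $\gamma>0$ such that for all $3\le d\le\gamma\sqrt{\log n}$, some function $g$ satisfies $L_d(g)\ge2^{\Omega(dn^{1/(d-2)})}\cdot L_{d+1}(g)$.
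\item An explicit separation: some polynomial-time computable function $f$ satisfies
\[ C^\Sigma_d(f)=2^{\Theta((n\log n)^{1/(d-1)})}\qquad\text{and}\qquad L^\Pi_d(f)\le2^{o(n^{1/(d-1)})}. \]
\end{enumerate}
\end{corollary}

To our knowledge, no superpolynomial separation of depth $d\ge3$ from \emph{any} larger depth was previously known at size $2^{n^{\alpha}}$ with $\alpha>1/(d-1)$.

The result has three limits. First, we obtain a gap of $2^{\Omega(n)}$ only for $d=3$, and for $d\ge4$ we say nothing about sizes beyond $2^{O(n^{1/(d-2)})}$. Second, the lower bounds are worst-case. Third, we do not improve the best explicit lower bound: the lower bound in item 4 equals that of \cite{LZ}, and only the two upper bounds accompanying it are new. An explicit function with depth-three complexity $2^{\Omega(n)}$ would give a superlinear lower bound for circuits of logarithmic depth \cite{Valiant}.

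\subsection{Proof Overview}

The separating function is a conjunction of $r$ functions of Andreev's type \cite{Andreev} on disjoint variables. Each one computes $k$ parities of $m$ bits apiece and looks up the result in its own table of $2^k$ entries. With an AND gate on top, the costs of the $r$ lookups add. With an OR gate on top, the obvious formula guesses all $r$ addresses, so the costs multiply to $2^{rk}$. We prove a direct product theorem, which says that this blow-up is necessary once the parities are long enough.

It suffices to show that each AND gate $h$ below the top OR accepts at most a $2^{-\Omega(rk)}$ fraction of the inputs. Since $h$ accepts only inputs on which all $r$ lookups return 1, its density equals its correlation with the product of the $r$ lookups, written in $\pm1$ notation. We bound this correlation in three steps.
\begin{enumerate}
\item If the inputs to $h$ have criticality at most $\lambda$, a $\Theta(1/\lambda)$-random restriction turns $h$ into a CNF of width $rk$.
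\item A further $\Theta(1/r)$-random restriction turns this CNF into a signed combination of CNFs of width $k/2048$, with total coefficient weight $O(1)$ in expectation.
\item A product of $r$ random tables has correlation $2^{-\Omega(rk)}$ with every CNF of this width on its $rk$ address bits.
\end{enumerate}
The parities survive both restrictions if $m\approx\lambda r$. For formulae of constant depth $d$ and size $2^{O(rk)}$ we have $\lambda\approx(rk)^{d-3}$. Thus $n=rkm\approx(rk)^{d-1}/k$, that is, $rk\approx(nk)^{1/(d-1)}$.

This three-step scheme is that of \cite{OpenAI,Chukhin,LZ}, and so are the two structural lemmas behind it (Lemmas \ref{lem:narrow} and \ref{lem:lists}), which we reprove for completeness. In the lower bounds of those works the final width is at most logarithmic, because the randomness in the hard function has to fit inside its input. Our contribution is to use the scheme at polynomial and even linear width, with a function for which it is tight and which is cheap for the dual class. Step 3 is a counting argument, but the objects counted have much shorter descriptions than the tables. This is how a function described by $r2^k$ bits comes to require size $2^{\Omega(rk)}$.

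\subsection*{Organization}
Section \ref{sec:prelims} fixes notation and states the results we cite. Section \ref{sec:narrow} carries out step 2 and Section \ref{sec:tables} carries out step 3. In Section \ref{sec:product} we prove the main lemma, the direct product theorem and Theorem \ref{thm:main}. Section \ref{sec:hierarchy} derives Corollary \ref{cor:hierarchy}.

\section{Preliminaries}\label{sec:prelims}

We write $[n]=\{1,\dots,n\}$ and $\log=\log_2$. Random objects are set in bold. For a function $g$ on a Boolean cube, $\E[g]$ is its average under the uniform distribution. A formula is identified with the $\zo$-valued function it computes.

\begin{definition}[formulae and circuits]
The $\Sigma_0$- and $\Pi_0$-formulae are the literals and the constants. For $d\ge1$, a \emph{$\Sigma_d$-formula} is an OR of one or more $\Pi_{d-1}$-formulae, and a \emph{$\Pi_d$-formula} is an AND of one or more $\Sigma_{d-1}$-formulae. Both are said to have depth $d$. The \emph{size} of a formula is its number of leaves.

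A \emph{$\Sigma_d$-circuit} is an AND-OR circuit over literals and constants, of depth at most $d$, whose output gate is an OR. A \emph{$\Pi_d$-circuit} is defined dually. The size of a circuit is its number of gates.
\end{definition}

A formula of depth $d$ and size $S$ has at most $dS$ gates. Conversely, we can unfold a circuit into a tree and merge adjacent gates of the same type. For $f$ on $n$ variables this gives
\begin{equation}\label{eq:unfold}
C^\Sigma_d(f)\le d\cdot L^\Sigma_d(f)\qquad\text{and}\qquad L^\Sigma_d(f)\le\left(C^\Sigma_d(f)+2n+2\right)^d.
\end{equation}

We use the standard formulae for parity.

\begin{claim}\label{clm:parity}
Let $e\ge2$ and $m\le s^{e-1}$. The parity of $m$ bits and its negation have $\Sigma_e$-formulae and $\Pi_e$-formulae of size at most $4^{s(e-1)}$.
\end{claim}
\begin{proof}
For $e=2$, the DNF and the CNF have at most $s2^{s-1}\le4^s$ leaves. For $e>2$, split the bits into at most $s$ groups of size at most $s^{e-2}$, and take the DNF in the parities of the groups. Substitute $\Pi_{e-1}$-formulae for its literals and merge adjacent AND gates. The $\Pi_e$ case is dual.
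\end{proof}

\subsection{Restrictions and criticality}

A \emph{restriction} is a map $\rho\colon[n]\to\{0,1,*\}$, and the variables mapped to $*$ are its \emph{stars}. We regard $g|_\rho$ as a function on the whole cube $\zo^n$ that ignores the variables fixed by $\rho$. The composition $\rho\sigma$ applies $\rho$ first and then applies $\sigma$ to the stars of $\rho$.

Under the distribution $\calR_p$, each variable is independently a star with probability $p$ and a uniform bit otherwise. The composition of independent samples from $\calR_{p_1}$ and $\calR_{p_2}$ has distribution $\calR_{p_1p_2}$.

\begin{definition}[criticality \cite{Rossman}]
For $\lambda\ge1$, a Boolean function $g$ is \emph{$\lambda$-critical} if
\[ \Pr_{\brho\sim\calR_p}\left[\DT(g|_{\brho})\ge t\right]\le(p\lambda)^t\qquad\text{for all }p\in[0,1]\text{ and all integers }t\ge1. \]
\end{definition}

\begin{theorem}[Harsha--Molli--Shankar {\cite[Theorem 1.1]{HMS}}]\label{thm:hms}
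There is an absolute constant $A\ge2$ such that, for every $e\ge1$, every formula of depth $e+1$ and size at most $S$ is $\left(A\left(\frac{\log S}{e}+1\right)\right)^e$-critical.
\end{theorem}

The size measure in \cite{HMS} counts bottom gates, so it is at most ours. Formulae of depth one are $2$-critical. Indeed, if a clause on $w$ variables has decision tree depth at least $t$ after restriction, then it has at least $t$ stars and no true literal. This has probability
\[ \sum_{a\ge t}\binom wa p^a\left(\tfrac{1-p}2\right)^{w-a}\le(2p)^t\sum_a\binom wa\left(\tfrac{1+p}2\right)^a\left(\tfrac{1-p}2\right)^{w-a}=(2p)^t. \]
Terms are handled in the same way.

\subsection{Mass and discrepancy}

A \emph{$b$-CNF} is a conjunction of clauses, each on at most $b$ distinct variables. The constants are $b$-CNFs. So is the indicator of any subcube, provided $b\ge1$.

\begin{definition}[mass and discrepancy]
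For $b\ge1$ and real-valued functions $G,g$ on a Boolean cube, let
\begin{align*}
\mass_b(G)&:=\min\Big\{\sum_i|c_i|\;:\;G=\sum_ic_iJ_i\text{ with each }J_i\text{ a }b\text{-CNF}\Big\},\\
\disc_b(g)&:=\max\big\{|\E[gJ]|\;:\;J\text{ is a }b\text{-CNF}\big\}.
\end{align*}
\end{definition}

Mass is subadditive, and multiplying by a $b$-CNF does not increase it. The definitions also give
\begin{equation}\label{eq:dual}
|\E[gG]|\le\mass_b(G)\cdot\disc_b(g).
\end{equation}

Finally, we need the hypercontractive inequality.

\begin{theorem}[Bonami \cite{Bonami}; see {\cite[Theorem 9.21]{ODonnell}}]\label{thm:bonami}
If $\bW$ is a real polynomial of degree at most $r$ in independent uniform signs, then $\|\bW\|_q\le(q-1)^{r/2}\|\bW\|_2$ for every $q\ge2$.
\end{theorem}

\section{Narrowing a CNF}\label{sec:narrow}

The switching lemma simplifies a $w$-CNF under $\calR_p$ when $pw$ is a small constant. The next lemma applies when $pw$ is large. The idea of a signed expansion comes from \cite{OpenAI}. The statement, with $1$ in place of $2$, is due to Chukhin \cite{Chukhin} (see \cite[Lemma 3.1]{LZ}). We give a proof in the style of Razborov's encoding argument \cite{Razborov}.

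\begin{lemma}\label{lem:narrow}
Let $1\le b\le w$ be integers, let $H$ be a $w$-CNF, and let $p=b/(64w)$. Then
\[ \E_{\brho\sim\calR_p}\left[\mass_b(H|_{\brho})\right]\le2. \]
\end{lemma}

\begin{proof}
Write $H=C_1\wedge\dots\wedge C_M$ and $H_{<i}:=\bigwedge_{j<i}C_j$. A restriction \emph{falsifies} a clause if it sets all of its literals to 0. Call $C_j$ \emph{wide} under $\rho$ if $\rho$ sets none of its literals to 1 and leaves more than $b$ of its variables as stars. In that case, let $\sigma_j$ be the assignment to these stars that falsifies $C_j$, and let $[\sigma_j]$ be the indicator of the corresponding subcube.

Call $\rho\sigma_j$ a \emph{successor} of $\rho$ if $C_j$ is wide under $\rho$ and $C_j$ is the first clause falsified by $\rho\sigma_j$. A successor determines its index $j$, and it has fewer stars than $\rho$. So we may define recursively
\[ Z(\rho):=1+\sum_{\rho'\text{ a successor of }\rho}Z(\rho'). \]

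\begin{claim}\label{clm:Z}
For every restriction $\rho$ and every $i\le M+1$, we have $\mass_b(H_{<i}|_\rho)\le Z(\rho)$.
\end{claim}
\begin{proof}
We use induction on the number of stars. Let $K$ be the conjunction of the clauses $C_j|_\rho$ for which $j<i$ and $C_j$ is not wide. Then $K$ is a $b$-CNF, and
\begin{equation}\label{eq:expand}
H_{<i}|_\rho=K\cdot\Big(1-\sum_{j<i,\ C_j\text{ wide}}[\sigma_j]\cdot H_{<j}|_{\rho\sigma_j}\Big).
\end{equation}
To see this, note that the $j$th summand indicates that $C_j|_\rho$ is the first false clause. Where $K=0$, both sides vanish. Where $K=1$, every false clause of index less than $i$ is wide, so the sum equals $1-H_{<i}|_\rho$.

If $\rho\sigma_j$ is not a successor, then it falsifies an earlier clause, and the $j$th summand is identically zero. If it is a successor, the summand has mass at most $Z(\rho\sigma_j)$ by induction. The claim now follows from \eqref{eq:expand}.
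\end{proof}

It remains to bound $\E[Z(\brho)]$. Fix $\rho'$. Every $\rho$ that has $\rho'$ as a successor is obtained by turning $a>b$ variables of the first clause falsified by $\rho'$ into stars. There are at most $\binom wa$ ways to do so, and each multiplies the probability under $\calR_p$ by $(2p/(1-p))^a\le(4p)^a$. Hence $\E[Z(\brho)]\le1+\theta\cdot\E[Z(\brho)]$, where
\[ \theta:=\sum_{a>b}\binom wa(4p)^a\le\sum_{a>b}\left(\frac{4epw}{a}\right)^a\le\sum_{a\ge2}\left(\frac e{16}\right)^a\le\frac12. \]
Thus $\E[Z(\brho)]\le2$, and Claim \ref{clm:Z} with $i=M+1$ completes the proof.
\end{proof}

\section{Products of random tables}\label{sec:tables}

In this section we find $r$ tables, on $k$ bits each, whose product has discrepancy $2^{-\Omega(rk)}$ against CNFs of width $\Omega(k)$.

\subsection{A small family of tests}

A union bound over all $b$-CNFs would suffice when $r$ is constant, but in general it loses a logarithmic factor in the width. The following lemma of Li and Zhong avoids this loss. The proof is theirs.

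\begin{lemma}[{\cite[Theorem 2.1]{LZ}}]\label{lem:lists}
Let $N,b\ge1$ be integers and $\ell:=\lceil2^{512b}(b\ln(2N+1)+1)\rceil$. There is a family $\calJ$ of at most $2^{N\ell}$ Boolean functions on $\zo^N$ such that every $b$-CNF on $N$ variables is a sum of at most $2^{N/32}$ members of $\calJ$.
\end{lemma}

\begin{proof}
A \emph{pattern} is an assignment to at most $b$ variables. There are at most $(2N+1)^b$ patterns. For a list $Y$ of $\ell$ points, let $\cl(Y)$ consist of the points $x$ such that every pattern extended by $x$ is also extended by a member of $Y$. Let $\calJ$ be the family of indicators of the sets $\cl(Y)$.

The zero function is an empty sum, so consider a satisfiable $b$-CNF. We split its set of solutions recursively. Suppose some pattern $\pi$ is extended by a nonzero fraction of the current set that is smaller than $2^{-512b}$. Then split the set into a \emph{positive} part, whose points extend $\pi$, and a \emph{negative} part, whose points do not. Both parts are nonempty solution sets of $b$-CNFs.

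A path to a leaf has at most $N/(512b)$ positive steps. The union of their patterns, which we call the \emph{signature} of the leaf, fixes at most $N/512$ variables, and every point of the leaf extends it. Suppose two leaves part at the pattern $\pi$. The signature of the one on the positive side extends $\pi$, and the signature of the other cannot. So signatures are distinct, and the number of leaves is at most
\[ \sum_{j\le N/512}2^j\binom Nj\le(1024e)^{N/512}\le2^{N/32}. \]

In a leaf $X$, every pattern that occurs has density at least $2^{-512b}$. A list of $\ell$ random points of $X$ misses some occurring pattern with probability at most $(2N+1)^b\exp(-\ell2^{-512b})<1$. Fix a list $Y$ that misses none, so that $X\subseteq\cl(Y)$. A point outside $X$ extends a pattern forbidden by one of the clauses defining $X$, so it lies outside $\cl(Y)$. Hence $X=\cl(Y)$.
\end{proof}

\subsection{Choosing the tables}

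For tables $T=(T_1,\dots,T_r)$ with $T_i\colon\zo^k\to\zo$, define $\chi_T\colon(\zo^k)^r\to\{-1,1\}$ by
\[ \chi_T(a_1,\dots,a_r):=\prod_{i=1}^r\left(2T_i(a_i)-1\right). \]

\begin{lemma}\label{lem:tables}
Let $k\ge2048$, $r\ge1$ and $N:=rk$, and suppose $\log N\le2^{k/8}$. Put $b:=\lfloor k/2048\rfloor$. There are tables $T$ such that $\E[T_i]\ge1/2$ for every $i$ and
\[ \disc_b(\chi_T)\le2^{-3N/32}. \]
\end{lemma}

\begin{proof}
Take $\ell$ and $\calJ$ from Lemma \ref{lem:lists}, and put $q:=2^{k/2}$. We have $2^{512b}\le2^{k/4}$ and $\ln(2N+1)\le2^{k/8+1}$. Therefore
\[ \ell\le k\cdot2^{3k/8+2}\le q/16. \]
Choose the tables uniformly and independently, so that the $r2^k$ values $\btau_i(a):=2\boldsymbol{T}_i(a)-1$ are independent uniform signs. For $J\in\calJ$, let
\[ \bW_J:=\E[\chi_{\boldsymbol T}J]=2^{-N}\sum_{a_1,\dots,a_r}J(a_1,\dots,a_r)\,\btau_1(a_1)\cdots\btau_r(a_r). \]
This is a multilinear polynomial of degree at most $r$ in the signs, and its monomials are distinct. So $\|\bW_J\|_2\le2^{-N/2}$, and Theorem \ref{thm:bonami} gives
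\[ \|\bW_J\|_q\le q^{r/2}\,2^{-N/2}=2^{-N/4}. \]
By Markov's inequality and a union bound,
\[ \Pr\left[\exists J\in\calJ\colon|\bW_J|>2^{-N/8}\right]\le2^{N\ell}\cdot2^{-qN/8}\le2^{-qN/16}<1. \]
Fix tables outside this event. Lemma \ref{lem:lists} then gives $\disc_b(\chi_T)\le2^{N/32}\cdot2^{-N/8}=2^{-3N/32}$. Complementing a table only changes the sign of $\chi_T$, so we may also arrange that $\E[T_i]\ge1/2$ for every $i$.
\end{proof}

\section{Bounds on formula size}\label{sec:product}

We now lift the discrepancy bound through parities and deduce Theorem \ref{thm:main}. For a function $\chi$ on $\zo^N$, let $\chi\circ\oplus_m$ be the function on $Nm$ variables that splits them into $N$ \emph{groups} of size $m$ and applies $\chi$ to the parities of the groups.

\begin{definition}[the separating function]
For tables $T=(T_1,\dots,T_r)$ on $k$ bits and $m\ge1$, the function $F_{T,m}$ on $rkm$ variables is
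\[ F_{T,m}(x):=\bigwedge_{i=1}^rT_i(y_{i,1},\dots,y_{i,k}),\qquad\text{where}\quad y_{i,j}:=\bigoplus_{l=1}^mx_{i,j,l}. \]
\end{definition}

\subsection{Main Lemma}

\begin{lemma}\label{lem:main}
Let $1\le b\le N$ be integers and $\chi\colon\zo^N\to[-1,1]$. Let $h$ be a conjunction of at most $2^N$ functions on $Nm$ variables, each of them $\lambda$-critical. If $m\ge2^{12}\lambda N/b$, then
\[ \big|\E[h\cdot(\chi\circ\oplus_m)]\big|\le2^{N/1000}\left(4^{-N}+2\disc_b(\chi)\right). \]
\end{lemma}

\begin{proof}
Write $\psi:=\chi\circ\oplus_m$. Sample $\brho_1\sim\calR_{p_1}$ and $\brho_2\sim\calR_{p_2}$ independently, where
\[ p_1:=\frac1{8\lambda},\qquad p_2:=\frac b{64N}, \]
and put $\brho:=\brho_1\brho_2$. Let $\calE$ be the event that $\brho$ leaves at least one star in every group. The following three claims describe the effect of these restrictions on $h$ and on $\psi$.

\begin{claim}\label{clm:cnf}
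Except with probability $4^{-N}$, the function $h|_{\brho_1}$ is an $N$-CNF.
\end{claim}
\begin{proof}
By criticality, each conjunct has decision tree depth at least $N$ under $\brho_1$ with probability at most $8^{-N}$. Take a union bound over the conjuncts. A conjunction of decision trees of depth less than $N$ is an $N$-CNF.
\end{proof}

\begin{claim}\label{clm:survive}
$\Pr[\calE]\ge2^{-N/1000}$.
\end{claim}
\begin{proof}
We have $p_1p_2m\ge8$, so a given group has no star with probability at most $e^{-8}$. The groups are independent, and $1-e^{-8}\ge2^{-1/1000}$.
\end{proof}

\begin{claim}\label{clm:disc}
If $\rho$ leaves a star in every group, then $\disc_b(\psi|_\rho)\le\disc_b(\chi)$.
\end{claim}
\begin{proof}
Let $J$ be a $b$-CNF, and select one star in each group. Fix all the other variables arbitrarily. Then $J$ becomes a $b$-CNF in the $N$ selected variables, and $\psi|_\rho$ becomes $\chi$ with some of its inputs negated. The class of $b$-CNFs is closed under negating inputs, so the product has average at most $\disc_b(\chi)$ in absolute value. Now average over the fixings.
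\end{proof}

The event $\calE$ depends only on the set of stars of $\brho$. Conditioned on any such set, the fixed variables are independent uniform bits. Consequently,
\begin{equation}\label{eq:condition}
\Pr[\calE]\cdot\E[h\psi]=\E_{\brho}\Big[\mathbf 1_{\calE}\cdot\E\big[h|_{\brho}\cdot\psi|_{\brho}\big]\Big].
\end{equation}
The inner average has absolute value at most 1. So the choices of $\brho_1$ excluded in Claim \ref{clm:cnf} contribute at most $4^{-N}$ to the right-hand side.

Fix any other choice $\rho_1$, so that $h|_{\rho_1}$ is an $N$-CNF. By \eqref{eq:dual}, Claim \ref{clm:disc} and Lemma \ref{lem:narrow}, the conditional expectation over $\brho_2$ has absolute value at most
\[ \disc_b(\chi)\cdot\E_{\brho_2}\Big[\mass_b\big((h|_{\rho_1})|_{\brho_2}\big)\Big]\le2\disc_b(\chi). \]
Dividing \eqref{eq:condition} by $\Pr[\calE]$ and applying Claim \ref{clm:survive} proves the lemma.
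\end{proof}

\subsection{A direct product theorem}

\begin{theorem}\label{thm:product}
Let $k$, $r$, $N=rk$ and $T$ be as in Lemma \ref{lem:tables}, and let $m\ge2^{24}\lambda r$. Suppose $F_{T,m}=h_1\vee\dots\vee h_S$, where each $h_t$ is a conjunction of at most $2^N$ functions that are $\lambda$-critical. Then $S\ge2^{N/32}$.
\end{theorem}

\begin{proof}
Put $b:=\lfloor k/2048\rfloor\ge k/4096$. Then $m\ge2^{12}\lambda N/b$, so Lemma \ref{lem:main} applies to $\chi_T$. The function $\chi_T\circ\oplus_m$ equals 1 wherever $F_{T,m}$ does, and hence wherever $h_t$ does. As $N\ge2048$, we obtain
\[ \E[h_t]=\E[h_t\cdot(\chi_T\circ\oplus_m)]\le2^{N/1000}\cdot3\cdot2^{-3N/32}\le2^{-N/16}. \]
On the other hand, $\E[F_{T,m}]=\prod_i\E[T_i]\ge2^{-r}$. Thus $S\ge2^{N/16-r}\ge2^{N/32}$.
\end{proof}

The next lemma gives the matching upper bound, together with the cheaper formula of the dual type.

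\begin{lemma}\label{lem:upper}
Let $d\ge3$, $m\le s^{d-2}$, $N=rk$ and $P:=4^{s(d-2)}$. For all nonconstant $F_{T,m}$,
\[ L^\Pi_d(F_{T,m})\le2^kNP\qquad\text{and}\qquad L^\Sigma_d(F_{T,m})\le2^NNP. \]
\end{lemma}

\begin{proof}
We have the two expressions
\begin{equation}\label{eq:forms}
F_{T,m}=\bigwedge_{i\in[r]}\ \bigwedge_{a\in T_i^{-1}(0)}\ \bigvee_{j\in[k]}[y_{i,j}\ne a_j]
=\bigvee_{a\in\prod_iT_i^{-1}(1)}\ \bigwedge_{i\in[r],\,j\in[k]}[y_{i,j}=a_{i,j}].
\end{equation}
Each bracket is a parity of $m$ bits or its negation. By Claim \ref{clm:parity}, we can substitute $\Sigma_{d-1}$-formulae of size at most $P$ in the first expression and $\Pi_{d-1}$-formulae of size at most $P$ in the second. Then merge adjacent gates of the same type.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:parameters}

Let $A$ be the constant of Theorem \ref{thm:hms}, increased to an integer if necessary. Put $\eta:=2^{-16}/A$ and $C:=\eta^{-2}$. The hypotheses on $k$ give
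\[ k\ge C,\qquad\log n\le2^{k/8},\qquad\frac Bk=\left(\frac n{k^{d-2}}\right)^{1/(d-1)}\ge C^{\frac{d-2}{d-1}}\ge\frac1\eta. \]
Choose
\[ r:=\lfloor\eta dB/k\rfloor,\qquad N:=rk,\qquad m:=\lfloor n/N\rfloor,\qquad\lambda:=2(5A\eta B)^{d-3}. \]
Then $r\ge3$ and $\eta dB/2\le N\le\eta dB$.

\begin{claim}\label{clm:lambda}
Every formula of depth $d-2$ and size at most $2^N$ is $\lambda$-critical, and $m\ge2^{24}\lambda r$.
\end{claim}
\begin{proof}
For $d=3$, the formula has depth one and $\lambda=2$. For $d\ge4$, apply Theorem \ref{thm:hms} with $e=d-3\ge d/4$, and note that $N/e+1\le4\eta B+1\le5\eta B$.

For the second assertion, use $B^{d-1}=nk$, $5A\eta\le1/2$ and $\eta^2\le2^{-34}$ to get
\[ 2^{24}\lambda rN\le2^{25}(5A\eta B)^{d-3}\cdot\frac{(\eta dB)^2}k\le2^{-9}\cdot\frac{d^2}{2^{d-3}}\cdot n\le\frac n2. \]
Hence $m\ge n/(2N)\ge2^{24}\lambda r$.
\end{proof}

In particular $N\le n$, so the hypotheses of Lemma \ref{lem:tables} hold. Take its tables $T$, and let $f$ be $F_{T,m}$ padded with dummy variables to length $n$. Dummy variables do not affect any of our complexity measures.

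\paragraph{Lower bound:} Consider a $\Sigma_d$-formula for $F_{T,m}$ of size less than $2^{N/32}$. It is an OR of fewer than $2^{N/32}$ conjunctions. Each conjunction has at most $2^N$ conjuncts, and these are $\lambda$-critical by Claim \ref{clm:lambda}. This contradicts Theorem \ref{thm:product}. So
\[ L^\Sigma_d(f)\ge2^{N/32}\ge2^{\eta dB/64}. \]

\paragraph{Upper bounds:} Since $N\ge\eta B$, we have $m\le n/N\le B^{d-2}/(\eta k)$. So Lemma \ref{lem:upper} applies with
\[ s:=\left\lceil B(\eta k)^{-1/(d-2)}\right\rceil=O\left(Bk^{-1/(d-2)}\right), \]
where we used $Bk^{-1/(d-2)}\ge B/k\ge1$. It gives $\log L^\Sigma_d(f)\le N+\log N+2ds=O(dB)$. Moreover $\log N\le\log k+dB/k$, so
\[ \log L^\Pi_d(f)\le k+\log N+2ds=O\left(k+dBk^{-1/(d-2)}\right). \]

\paragraph{Circuits:} By \eqref{eq:unfold}, we have $2^{\eta B/64}-2n-2\le C^\Sigma_d(f)\le d\cdot2^{O(dB)}$. For fixed $d$ we have $B\ge n^{1/(d-1)}$, so $C^\Sigma_d(f)=2^{\Theta(B)}$. \qed

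\section{Depth hierarchy theorems}\label{sec:hierarchy}

We first convert a separation of $\Sigma_d$ from $\Pi_d$ into a separation of consecutive depths.

\begin{claim}\label{clm:flip}
Let $d\ge2$ and $g(z,x):=z\oplus f(x)$, where $z$ is a new variable. Then
\[ L_d(g)\ge L^\Sigma_d(f),\qquad C_d(g)\ge C^\Sigma_d(f),\qquad L_{d+1}(g)\le4L^\Pi_d(f). \]
\end{claim}
\begin{proof}
Take a depth-$d$ formula or circuit for $g$. If its top gate is an OR, set $z=0$. If it is an AND, set $z=1$ and negate using De Morgan's laws. Either way, we obtain a $\Sigma_d$-formula or $\Sigma_d$-circuit for $f$ that is no larger.

For the upper bound, write $g=(\neg z\wedge f)\vee(z\wedge\neg f)$ and let $S:=L^\Pi_d(f)$. The first disjunct has a $\Pi_d$-formula of size $S+1$. The second has a $\Sigma_d$-formula of size at most $2S$, obtained by attaching $z$ to each AND gate below the top gate of the formula for $\neg f$.
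\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hierarchy}]
Let $f$ be given by Theorem \ref{thm:main} and let $g$ be as in Claim \ref{clm:flip}. There are absolute constants $c_1,c_2>0$ such that
\begin{equation}\label{eq:three}
L_d(g)\ge2^{c_1dB},\qquad C_d(g)\ge2^{c_1B}-2n-2,\qquad L_{d+1}(g)\le2^{c_2\left(k+dBk^{-1/(d-2)}\right)}.
\end{equation}

\paragraph{Item 1:} Take $k:=\lfloor\delta n^{1/(d-2)}\rfloor$ for a constant $\delta\le1/C$. Then $k\le\sqrt\delta\,B$, so
\[ \log L_{d+1}(g)\le c_2\left(\sqrt\delta+o(1)\right)B. \]
Choose $\delta$ so that $c\,c_2\sqrt\delta\le c_1/4$. For large $n$, this gives $C_d(g)\ge2^{c_1B/2}\cdot L_{d+1}(g)^c$. Finally, $B\ge k=\Omega(n^{1/(d-2)})$.

\paragraph{Item 2:} Take $k:=\lceil n^\alpha\rceil$, so that $B=\Theta(n^{(1+\alpha)/(d-1)})$. The lower bound on $\alpha$ is equivalent to
\[ \frac{1+\alpha}{d-1}-\frac\alpha{d-2}\le\alpha. \]
Hence $Bk^{-1/(d-2)}=O(k)$, and \eqref{eq:three} gives both bounds.

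\paragraph{Item 3:} Take $k$ as in item 1, with $\delta$ a small absolute constant. For $d\le\gamma\sqrt{\log n}$ and large $n$, we have $k\ge n^{1/(2(d-2))}\ge C\log\log n$, and so $k^{1/(d-2)}\ge2^{1/(2\gamma^2)}$. Therefore
\[ \log L_{d+1}(g)\le c_2\left(\sqrt\delta+2^{-1/(2\gamma^2)}\right)dB\le c_1dB/2 \]
when $\delta$ and $\gamma$ are small enough. It follows that $L_d(g)/L_{d+1}(g)\ge2^{c_1dB/2}=2^{\Omega(dn^{1/(d-2)})}$.

\paragraph{Item 4:} Take $k:=\lfloor\frac14\log n\rfloor$, and choose $r$ and $m$ as in Section \ref{sec:parameters}. For large $n$, the tables have $r2^k\le n$ entries in total. Make these entries part of the input. The function $(T,x)\mapsto F_{T,m}(x)$ then has $\Theta(n)$ variables and is computable in polynomial time.

Fixing $T$ to the tables of Lemma \ref{lem:tables} gives the lower bound of Theorem \ref{thm:main}. For the upper bounds, let $a$ range over all addresses in \eqref{eq:forms}. Add the literal $T_i(a)$ to each disjunction in the first expression, and the literals $T_i(a_i)$ to each conjunction in the second. The bounds of Lemma \ref{lem:upper} at most double. Finally, $B=\Theta((n\log n)^{1/(d-1)})$ and
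\[ k+Bk^{-1/(d-2)}=k+n^{1/(d-1)}\cdot k^{-\frac1{(d-1)(d-2)}}=o\left(n^{1/(d-1)}\right).\qedhere \]
\end{proof}

{\small
\begin{thebibliography}{99}

\bibitem{Andreev} A.~E. Andreev. On a method for obtaining more than quadratic effective lower bounds for the complexity of $\pi$-schemes. \emph{Moscow Univ.\ Math.\ Bull.}, 42(1):63--66, 1987.

\bibitem{Bonami} A.~Bonami. \'Etude des coefficients de Fourier des fonctions de $L^p(G)$. \emph{Ann.\ Inst.\ Fourier}, 20(2):335--402, 1970.

\bibitem{Chukhin} N.~Chukhin. Preprint, 2026. Cited as reported in \cite[Sections 1 and 3]{LZ}.

\bibitem{HMS} P.~Harsha, T.~Molli and A.~Shankar. Criticality of $\AC^0$-formulae. In \emph{Proc.\ 38th Comput.\ Complexity Conf.}, 2023. arXiv:2212.08397.

\bibitem{Hastad} J.~\hastad. Almost optimal lower bounds for small depth circuits. In \emph{Randomness and Computation}, volume~5 of \emph{Advances in Computing Research}, pages 143--170, 1989.

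\bibitem{HRST} J.~\hastad, B.~Rossman, R.~A. Servedio and L.-Y. Tan. An average-case depth hierarchy theorem for Boolean circuits. \emph{J.\ ACM}, 64(5), 2017.

\bibitem{Ilango} R.~Ilango. Constant depth formula and partial function versions of MCSP are hard. In \emph{Proc.\ 61st FOCS}, 2020. Full version: ECCC TR20-183.

\bibitem{LZ} X.~Li and Y.~Zhong. Short point lists for CNFs and stronger constant-depth circuit hardness. arXiv:2610.27127, 2026.

\bibitem{ODonnell} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{OpenAI} OpenAI. Beyond the square-root exponent for depth-three Boolean circuits. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{Razborov} A.~A. Razborov. Bounded arithmetic and lower bounds in Boolean complexity. In \emph{Feasible Mathematics II}, pages 344--386. Birkh\"auser, 1995.

\bibitem{Rossman} B.~Rossman. Criticality of regular formulas. In \emph{Proc.\ 34th Comput.\ Complexity Conf.}, 2019.

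\bibitem{Sipser} M.~Sipser. Borel sets and circuit complexity. In \emph{Proc.\ 15th STOC}, pages 61--69, 1983.

\bibitem{Valiant} L.~G. Valiant. Graph-theoretic arguments in low-level complexity. In \emph{Proc.\ 6th MFCS}, pages 162--176, 1977.

\bibitem{Yao} A.~C. Yao. Separating the polynomial-time hierarchy by oracles. In \emph{Proc.\ 26th FOCS}, pages 1--10, 1985.

\end{thebibliography}
}

\end{document}
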